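# Crossing probabilities in boxes and annuli for the critical three-dimensional FK-Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Russo–Seymour–Welsh bounds at all scales for the critical FK-Ising model on $\mathbb Z^3$. Boxes of bounded aspect ratio are crossed with probability bounded from below, even under free boundary conditions. Annuli fail to be crossed with probability bounded from below, even under wired ones. The proof develops a potential theory for spin correlations, starting from recent one- and two-point estimates of Huang and of Li, Mei and Xia.

As applications we obtain quasi-multiplicativity of the one-arm probability, polynomial ratio mixing, tightness of the number of crossing clusters, and bounded interface free energy at criticality.

## 1. Introduction

The critical Ising model is now well understood in the plane. Much of this understanding rests on Russo–Seymour–Welsh (RSW) estimates, which keep crossing probabilities away from $0$ and $1$ at every scale. They are the source of decorrelation between scales, of the calculus of arm events, and of compactness.

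Dimension three has neither duality nor discrete holomorphicity, and two paths need not meet. Progress there has mostly concerned correlation functions. The phase transition is continuous [ADS], the two-point function obeys nontrivial lower bounds [DP], and the one-arm probability decays polynomially [Pei] (see also [EGPS]). Very recently, Huang [Hua] and Chang, Liu, Ma and Xu [CLMX] obtained a sharp bound on the bubble diagram. Li, Mei and Xia [LMX] deduced from it that the one-arm probability is comparable to the square root of the two-point function. In this paper we establish RSW estimates in dimension three.

Recall that the spin-Ising model on a finite graph $\Omega\subset\mathbb Z^3$ gives weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y)$ to $\sigma\in\{\pm1\}^\Omega$. The FK-Ising measure $\phi^\xi_\Omega$ gives a set $\omega$ of open edges the weight $(e^{2\beta}-1)^{|\omega|}2^{k(\omega,\xi)}$. The boundary conditions $\xi$ are a partition of the boundary vertices, and $k(\omega,\xi)$ counts clusters once the vertices of each class have been wired together. Singletons of $\xi$ are called free. We write $A\leftrightarrow B$ if an open path joins $A$ to $B$.

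Throughout, $\beta=\beta_c(\mathbb Z^3)$ and distances are taken in the supremum norm. We set $\Lambda_n(z)=\{x:|x-z|\le n\}$, $\Lambda_n=\Lambda_n(0)$ and $\partial\Lambda_n=\{x:|x|=n\}$.

### 1.1. Main statement

**Theorem 1.1.** *For each $L\ge1$ there exists $\eta=\eta(L)>0$ such that the following holds for every $n\ge1$.*

*(i) If $\Omega$ is a box with side lengths in $[n,Ln]$ and $F,F'$ are opposite faces of $\Omega$, then for all boundary conditions $\xi$,*
$$\phi^\xi_\Omega[F\leftrightarrow F']\ge\eta .$$

*(ii) Let $\Omega$ be any finite subgraph of $\mathbb Z^3$ and let $A\subset\Omega$ have diameter at most $Ln$. If $\xi$ leaves free every vertex $x$ with $0<\operatorname{dist}(x,A)<n$, then*
$$\phi^\xi_\Omega\big[A\leftrightarrow\{x:\operatorname{dist}(x,A)\ge n\}\big]\le1-\eta .$$

Part (ii) covers annuli with arbitrary boundary conditions, and boxes with wired ends and free sides. Part (i) is proved for flat faces only: we do not treat rough free boundaries.

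In the plane, such bounds are due to Duminil-Copin, Hongler and Nolin [DHN] for rectangles and to Chelkak, Duminil-Copin and Hongler [CDH] for arbitrary topological rectangles. See [DST, DMT] for other cluster weights and [CW] for s-embeddings. Above two dimensions, boundedness of crossing probabilities has served as a postulate from which hyperscaling follows; see [BCKS, Aiz97] for Bernoulli percolation. Guo, Li and Zeng [GLZ] obtain quasi-multiplicativity for that model on $\mathbb Z^3$, using an annulus estimate from a companion paper in preparation.

For the Ising model on $\mathbb Z^3$, the closest result that we know is [LMX, Proposition 3.1]. It implies that a distant plus boundary increases the probability of a spin event by at most a constant factor. To our knowledge, neither part of Theorem 1.1 was known.

The main difficulty is that one- and two-point estimates only see clusters of large volume, whereas an annulus might be crossed by many thin clusters. We rule this out by an induction on scales. It shows that a long backbone of the high-temperature expansion lowers the spin correlations around it by a positive fraction. In the role that random walk estimates play in [CDH], we use an inequality valid for all ferromagnets (Lemma 3.1).

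### 1.2. Applications

We write $X\lesssim Y$ if $X\le CY$ for an absolute constant $C$, and $X\asymp Y$ if also $Y\lesssim X$. Let $G_0$ be the critical two-point function on $\mathbb Z^3$, and put
$$g(n)=G_0(0,ne_1),\qquad \pi(n)=\sqrt{g(n)} .$$
Non-integer radii are rounded down. Let $\mathcal A(r,R)$ be the graph induced on $\{x:r\le|x|\le R\}$.

**Theorem 1.2 (Quasi-multiplicativity).** *For all $1\le r\le R/2$ and all boundary conditions $\xi$,*
$$\phi^\xi_{\mathcal A(r,R)}[\partial\Lambda_r\leftrightarrow\partial\Lambda_R]\asymp\frac{\pi(R)}{\pi(r)} .$$

**Theorem 1.3 (Ratio mixing).** *For all $1\le r\le R/2$, all $\xi,\xi'$, and every event $E$ depending on the edges of $\Lambda_r$,*
$$\big|\phi^\xi_{\Lambda_R}[E]-\phi^{\xi'}_{\Lambda_R}[E]\big|\lesssim (r/R)^{1/2}\,\phi^{\xi'}_{\Lambda_R}[E].$$

**Corollary 1.4.** *The number $N$ of clusters of $\Lambda_{2n}$ joining $\Lambda_n$ to $\partial\Lambda_{2n}$ satisfies $\phi^\xi_{\Lambda_{2n}}[2^N]\lesssim1$.*

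The last statement is the critical-point form of Widom's hyperscaling relation: an interface of area $n^2$ costs a free energy of order one.

**Corollary 1.5.** *Let $Z^{++}_n$ and $Z^{+-}_n$ be the critical spin-Ising partition functions of $\Lambda_n$ with two opposite faces fixed to the indicated signs and the other faces free. Then $\log(Z^{++}_n/Z^{+-}_n)\asymp1$.*

## 2. FK-Ising model on finite networks

### 2.1. Networks and correlation inequalities

A *network* $\Gamma$ is a finite multigraph with couplings $J_e\ge0$. We write $G=G_\Gamma$ for its zero-field two-point function and $\phi_\Gamma$ for its free FK-Ising measure, so that $G(x,y)=\phi_\Gamma[x\leftrightarrow y]$. Wiring identifies vertices. Conditioning on some edges contracts the open ones and deletes the closed ones. Splitting an edge into parallel edges with the same total coupling changes neither $G$ nor the law of the clusters.

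We use without comment the Griffiths and FKG inequalities, the domain Markov property and the comparison of boundary conditions [Gri]. For every external field $h$, of arbitrary signs,
$$0\le\langle\sigma_x;\sigma_y\rangle_h\le G(x,y). \tag{2.1}$$
The upper bound is due to Ding, Song and Sun [DSS, Corollary 1.3]. Pinning a set $S$ of vertices to $+1$, we deduce that
$$G_\Gamma(x,y)\le\langle\sigma_x\sigma_y\rangle^{S+}\le G_{\Gamma\setminus S}(x,y)+\langle\sigma_x\rangle^{S+}\langle\sigma_y\rangle^{S+}. \tag{2.2}$$
Let $\Upsilon$ be minus the four-point Ursell function:
$$\Upsilon(s,y,a,b)=G(s,y)G(a,b)+G(s,a)G(y,b)+G(s,b)G(y,a)-\langle\sigma_s\sigma_y\sigma_a\sigma_b\rangle .$$
It is symmetric, and Aizenman's random current formula [Aiz82] gives
$$0\le\Upsilon(s,y,a,b)\le2G(s,a)G(y,b). \tag{2.3}$$

*A box written in place of a vertex denotes the average over that box.* For instance, $G(s,Q)=|Q|^{-1}\sum_{y\in Q}G(s,y)$.

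### 2.2. Input from earlier work

We rely on the following results from recent preprints.

**Theorem 2.1.**

*(a) ([Hua, Theorem 5.1], [CLMX, Theorem 2.11], in the form (UB) stated in [LMX].) For $n\ge1$, $\sum_{x\in\Lambda_n}G_0(0,x)^2\lesssim n^3g(n)^2$.*

*(b) ([LMX, Proposition 1.3], together with (a).) For $n\ge1$, $\langle\sigma_0\rangle^+_{\Lambda_n}\lesssim\pi(n)$.*

*(c) ([LMX, Theorem 1.4].) In every network, $\phi_\Gamma[a\leftrightarrow b\leftrightarrow t]\le2\sqrt{G(a,b)G(a,t)G(b,t)}$.*

Let $\chi_n=\sum_{x\in\Lambda_n}G_0(0,x)$. By [MMS], $g$ is nonincreasing and $g(3|x|)\le G_0(0,x)\le g(|x|)$. The sliding-scale infrared bound [AD, Theorem 5.6] states that $\chi_R/R^2\lesssim\chi_r/r^2$ for $1\le r\le R$. Hence
$$\chi_n\asymp n^3g(n),\qquad (r/R)^{3/2}\lesssim\frac{g(R)}{g(r)}\lesssim\frac rR\qquad(1\le r\le R). \tag{2.4}$$
Indeed, the first estimate follows from (a) and the Cauchy–Schwarz inequality, and it turns the infrared bound into the last estimate. The middle one holds because $r^3g(r)^2\lesssim\sum_{\Lambda_R}G_0^2\lesssim R^3g(R)^2$.

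### 2.3. Regular boxes

A network is *regular* in a box $\Lambda\subset\mathbb Z^3$ if it contains the vertices of $\Lambda$, joins neighbours in $\Lambda$ by edges of total coupling $\beta_c$, and has no further edge with an endpoint in the interior of $\Lambda$. Nothing is assumed elsewhere. By Theorem 2.1(b), in a network regular in $\Lambda_n(y)$ the vertex $y$ is connected to distance $n$ with probability $\lesssim\pi(n)$.

**Lemma 2.2.** *There exists $M\ge100$ such that, if $\Gamma$ is regular in $\Lambda_{Mn}(z)$, then $G(x,y)\asymp g(|x-y|)$ for all $x,y\in\Lambda_{10n}(z)$.*

*Proof.* Both $G(x,y)$ and $G_0(x,y)$ lie between the free and the plus correlations in the interior of $\Lambda_{Mn}(z)$. By (2.2), Theorem 2.1(b) and (2.4), these differ by $\lesssim g(n)/M$. On the other hand, $G_0(x,y)\asymp g(|x-y|)\gtrsim g(n)$. ∎

We fix this $M$. In the setting of the lemma, $G(y,B)\asymp g(n)$ for every $y\in\Lambda_{10n}(z)$ and every box $B=\Lambda_m(z)$ with $n\le m\le10n$.

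### 2.4. Backbones

We use a version of the backbone expansion of [Aiz82, ABF]. Order the edges of $\Gamma$. A *walk* from $s$ is a sequence of steps of the following kind. Take the first remaining edge $e$ at the current vertex, delete it, and either stay or cross it. The step has weight $(Z'/Z)\cosh J_e$ or $(Z'/Z)\sinh J_e$ respectively, where $Z$ and $Z'$ are the partition functions before and after the deletion.

For a walk $\gamma$, let $\rho(\gamma)$ be the product of these weights, $\gamma_*$ its last vertex, and $G_\gamma\le G$ the two-point function of the remaining network $\Gamma\setminus\gamma$. We write $a\in\gamma$ if $\gamma$ visits $a$.

Since $e^{J\sigma\sigma'}=\cosh J+\sigma\sigma'\sinh J$, the quantity $\rho(\gamma)\langle\sigma_{\gamma_*}F\rangle_{\Gamma\setminus\gamma}$ equals its sum over the two one-step extensions of $\gamma$, for any product of spins $F$. If no step is possible, it is nonnegative, and it vanishes unless $F$ involves $\sigma_{\gamma_*}$.

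A *stopping set* is a set $\mathcal T$ of walks from $s$, none of which is a proper initial segment of another. By the above,
$$\sum_{\gamma\in\mathcal T}\rho(\gamma)G_\gamma(\gamma_*,y)\le G(s,y). \tag{2.5}$$
Write $\gamma:s\to t$ if $\gamma$ ends at its first visit to $t$. These walks have total weight $G(s,t)$, and normalizing gives the law $\mathbb P^{s,t}$ of the *backbone*. Given an initial segment $\gamma$, the rest is the backbone from $\gamma_*$ to $t$ in $\Gamma\setminus\gamma$.

The backbone can be coupled with $\phi_\Gamma[\,\cdot\mid s\leftrightarrow t]$ so that it crosses only open edges. To do so, sample an edge set with odd degree exactly at $s$ and $t$, with weight $\prod\tanh J_e$. The walk that crosses precisely the edges of this set has law $\mathbb P^{s,t}$. Adding each other edge independently with probability $\tanh J_e$ produces the conditioned FK measure, as in [GJ].

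Define the *loss* caused by a walk, and its total over backbones, by
$$\ell_\gamma(a,b)=G(a,b)-G_\gamma(a,b)\mathbf 1_{a,b\notin\gamma},\qquad \mathcal L(s,y;a,b)=\sum_{\gamma:s\to y}\rho(\gamma)\ell_\gamma(a,b).$$
The loss is nonnegative and increases along the walk. Moreover,
$$\mathcal L(s,y;a,b)\le\Upsilon(s,y,a,b)\le\mathcal L(s,y;a,b)+\mathcal L(s,a;y,b)+\mathcal L(s,b;y,a). \tag{2.6}$$
For distinct points, expand $\langle\sigma_s\sigma_y\sigma_a\sigma_b\rangle$ until the walk first meets $\{y,a,b\}$. This gives equality on the right. If the points are $u,u,v,v'$ in some order, then $\Upsilon=2G(u,v)G(u,v')$. Two of the three terms then equal $G(u,v)G(u,v')$, and the third is at most this by (2.5).

Finally, let $\Gamma$ be regular in $\Lambda_{Mn}(z)$, with all couplings at most $n^{-10}$, and let $B$ be a box as after Lemma 2.2. A step changes the two-point function by at most $n^{-10}$ and visits at most one new vertex. Hence
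$$\text{one step increases }\ell_\gamma(B,B)\text{ by }\lesssim n^{-3}g(n). \tag{2.7}$$

### 2.5. Two consequences of the domain Markov property

**Lemma 2.3.** *Let $U$ be a subgraph of $\Gamma$ and let $X,Y\subset U$. Suppose that $X\not\leftrightarrow Y$ has probability at least $\theta$ in $U$ when all vertices at which $U$ is attached to the rest of $\Gamma$ are wired together. Then the number $N$ of clusters of $\omega|_U$ meeting both $X$ and $Y$ satisfies $\phi_\Gamma[2^N\mid\omega\text{ outside }U]\le1/\theta$.*

*Proof.* Work conditionally on the edges outside $U$. The expectation of $2^N$ is the sum, over collections $\mathcal C$ of subgraphs, of the probability that all members of $\mathcal C$ are crossing clusters. Given this event, there is no other crossing cluster with probability at least $\theta$. The events that $\mathcal C$ is exactly the collection of crossing clusters are disjoint. ∎

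**Lemma 2.4.** *Let $\Gamma'$ be obtained from $\Gamma$ by wiring some vertices of a set $S$, and let $U$ be a subgraph disjoint from $S$. Suppose that $\phi_{\Gamma'}[S\not\leftrightarrow U\mid\omega|_U]\ge\theta$. Then $\theta\phi_{\Gamma'}[E]\le\phi_\Gamma[E]$ for increasing events $E$ depending on $U$, and $\phi_{\Gamma'}[E]\ge\theta\phi_\Gamma[E]$ for decreasing ones.*

*Proof.* Explore the clusters of $S$. If they avoid $U$, the remaining configuration is dominated by $\phi_\Gamma$. ∎

## 3. Potential theory for spin correlations

### 3.1. A reversed resolvent inequality

For $\mu\ge0$ on the vertices, write $(G\mu G)(x,a)=\sum_yG(x,y)\mu(y)G(y,a)$.

**Lemma 3.1.** *In every network, $G\ge G\mu G-G\mu G\mu G$ entrywise.*

The proof uses Eldan's stochastic localization [Eld]. Bauerschmidt and Dagallier [BD] combined a similar flow with (2.1) for a different purpose.

*Proof.* Let $Z(h)=\langle e^{h\cdot\sigma}\rangle$, $m_x(h)=\langle\sigma_x\rangle_h$ and $C_h(x,y)=\partial_ym_x=\langle\sigma_x;\sigma_y\rangle_h$. Let $h_t$ have independent centred Gaussian coordinates of variances $t\mu(y)$, and set
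$$\mathbb E_t[f]=e^{-t\sum\mu/2}\,\mathbb E[f(h_t)Z(h_t)].$$
Then $\mathbb E_t[1]=1$ and $\mathbb E_t[\langle\sigma_x\sigma_a\rangle_h]=G(x,a)$. Thus $D_t:=G-\mathbb E_t[C_h]$ has entries $\mathbb E_t[m_xm_a]$, and $D_0=0$.

Both $Z$ and $m_xZ$ satisfy $\partial_y^2f=f$. Consequently $(\partial_y^2-1)(m_xm_aZ)=2Z\,\partial_ym_x\,\partial_ym_a$, and the heat equation gives
$$\frac{d}{dt}D_t=\mathbb E_t[C_h\mu C_h].$$
By (2.1), $0\le C_h\le G$, so $D_t\le tG\mu G$. Since $(G-C_h)\mu(G-C_h)\ge0$ entrywise,
$$\frac d{dt}D_t\ge G\mu G-D_t\mu G-G\mu D_t\ge G\mu G-2t\,G\mu G\mu G .$$
Integrate over $[0,1]$ and use $G\ge D_1$. ∎

**Lemma 3.2.** *Let $\Gamma$ be regular in $\Lambda_{Mn}(z)$, let $B=\Lambda_m(z)$ with $n\le m\le10n$, and let $s,t$ be any vertices.*

*(a) $G(s,a)\gtrsim G(s,\Lambda_{10n}(z))$ for every $a\in\Lambda_{10n}(z)$. In particular, the averages $G(s,B)$ for different $m$ are comparable.*

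*(b) $G(s,B)G(B,t)\lesssim g(n)G(s,t)$.*

*(c) Let $G'$ be the two-point function after deleting some edges of $\Gamma$. Let $\mu\ge0$ be supported on $\{y\in B:G'(y,B)\ge G(y,B)/2\}$ and satisfy $\sum_{y'}\mu(y')g(|y-y'|)\le1$ for all $y\in B$. Then*
$$\sum_y\mu(y)G'(s,y)\lesssim G'(s,B)/g(n).$$

*Proof.* Put $\Lambda=\Lambda_{10n}(z)$ and $\nu=\varepsilon\mathbf 1_\Lambda/(n^3g(n))$. For $y,y',a\in\Lambda$, one of $|y-y'|$ and $|y'-a|$ is at least $|y-a|/2$. So Lemma 2.2 and (2.4) give $(G\nu G)(y,a)\lesssim\varepsilon G(y,a)$. For a small absolute $\varepsilon$, Lemma 3.1 yields
$$G(s,a)\ge\tfrac12(G\nu G)(s,a)\qquad\text{for all $s$ and all $a\in\Lambda$}.$$
This proves (a). It also shows that $(G\nu G)(y,t)\le2G(y,t)$ for $y\in\Lambda$. Lemma 3.1 applied to $\nu/4$ then gives $G(s,t)\ge\frac18(G\nu G)(s,t)$, and (b) follows from (a).

For (c), apply Lemma 3.1 to $G'$ and $\varepsilon\mu$, and average one endpoint over $B$:
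$$G'(s,B)\ge\varepsilon\sum_y\mu(y)G'(s,y)\,(c-C\varepsilon)\,g(n).$$
It remains to take $\varepsilon$ small. ∎

### 3.2. The four-point function with an arbitrary source

In this subsection $\Gamma$ is regular in $\Lambda_{Mn}(z)$, $Q=\Lambda_n(z)$ and $g=g(n)$. For $W\subset Q$, write
$$G_\gamma[W]=|Q|^{-1}\sum_{a\in W}G_\gamma(\gamma_*,a).$$
A stopping set $\mathcal T$ is *$\delta$-admissible* if $\ell_\gamma(Q,Q)\le\delta g$ for every walk $\gamma$ from $s$ that has no proper initial segment in $\mathcal T$. This includes the members of $\mathcal T$.

**Lemma 3.3.** *If $\mathcal T$ is $\delta$-admissible and the sets $E_\gamma\subset Q$ satisfy $|E_\gamma|\le\delta|Q|$, then*
$$\Upsilon(s,Q,Q,Q)\lesssim g\Big(\delta\,G(s,Q)+\sum_{\gamma\in\mathcal T}\rho(\gamma)G_\gamma[Q\setminus E_\gamma]\Big).$$

*Proof.* By (2.6), the left side is at most $3\mathcal L(s,Q;Q,Q)$. Fix a target $y\in Q$. Walks $s\to y$ with no initial segment in $\mathcal T$ contribute at most $\delta gG(s,y)$.

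For a walk with an initial segment $\gamma\in\mathcal T$, the loss is at most $\ell_\gamma$ plus the loss caused by the continuation in $\Gamma\setminus\gamma$. The terms $\ell_\gamma$ contribute at most $\delta gG(s,y)$. For pairs $(a,b)$ with $a\in E_\gamma$, bound the loss by $G(a,b)$. These pairs contribute $\lesssim\delta gG(s,y)$. For $a\notin E_\gamma$, apply (2.6) and (2.3) in $\Gamma\setminus\gamma$: the total loss over all continuations is at most $2G_\gamma(\gamma_*,a)G(y,b)$. Now average over $a,b,y$. ∎

**Proposition 3.4.** *For every vertex $s$, $\Upsilon(s,Q,Q,Q)\gtrsim g\,G(s,Q)$. Consequently, there is an absolute $\delta_0>0$ such that, for $\delta_0$-admissible $\mathcal T$ and $|E_\gamma|\le\delta_0|Q|$,*
$$\sum_{\gamma\in\mathcal T}\rho(\gamma)G_\gamma[Q\setminus E_\gamma]\gtrsim G(s,Q). \tag{3.1}$$

A finite-graph inequality of Huang serves a related purpose in [LMX, Section 5]. We give a direct argument.

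*Proof.* The second claim follows from the first and Lemma 3.3. Since $\Upsilon(s,y,y,y)=2G(s,y)$, we may assume that $n$ is large. After splitting edges, we may also assume that (2.7) holds.

*Step 1: sources in $Q$.* Let $S=\sum_{y\in Q}\sigma_y$, so that $\langle S^2\rangle\asymp n^6g$. By the Lee–Yang theorem, $\langle e^{hS}\rangle=\prod_k(1+h^2/t_k^2)$ with real $t_k$. As in [New], it follows that for a field $h>0$ on $Q$,
$$\langle S\rangle_h=\sum_k\frac{2h}{t_k^2+h^2}\ge h\langle S^2\rangle-\frac{h^3}6|Q|^4\,\Upsilon(Q,Q,Q,Q).$$
On the other hand, impose plus boundary conditions at distance $\varepsilon n$ from $y\in Q$. Then (2.1) and Theorem 2.1(b) give $\langle\sigma_y\rangle_h\le C\pi(\varepsilon n)+h\chi_{\varepsilon n}$.

By (2.4), $\chi_{\varepsilon n}\lesssim\varepsilon^{3/2}n^3g$. Fix $\varepsilon$ small, and then take $h=C'/(n^3\sqrt g)$ with $C'$ large. This gives $\langle S\rangle_h\le h\langle S^2\rangle/2$, and therefore $\Upsilon(Q,Q,Q,Q)\gtrsim g^2$.

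*Step 2: an arbitrary source.* Let $\delta>0$ be a small absolute constant. For $y\in Q$, let $\mathcal T_y$ consist of the walks from $y$ stopped when $\ell_\gamma(Q,Q)$ first reaches $\delta g$. This set is $2\delta$-admissible by (2.7). Its members visit $\lesssim\delta|Q|$ vertices of $Q$, because $\ell_\gamma(a,Q)\gtrsim g$ for $a\in\gamma\cap Q$. By Step 1 and Lemma 3.3 averaged over $y$, any sets $E_\gamma$ with $|E_\gamma|\lesssim\delta|Q|$ satisfy
$$|Q|^{-1}\sum_{y\in Q}\sum_{\gamma\in\mathcal T_y}\rho(\gamma)G_\gamma[Q\setminus E_\gamma]\gtrsim g. \tag{3.2}$$
Put $\alpha=G(s,Q)$, which we may assume to be positive. For $\gamma\in\mathcal T_y$ there are two cases.

If $\ell_\gamma(s,Q)\ge\delta\alpha$, take $E_\gamma=\gamma\cap Q$. The continuations of $\gamma$ to points of $Q\setminus E_\gamma$ contribute at least $\delta\alpha\rho(\gamma)G_\gamma[Q\setminus E_\gamma]$ to $\mathcal L(y,Q;s,Q)$.

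If $\ell_\gamma(s,Q)<\delta\alpha$, then $s\notin\gamma$. Lemma 3.2(a) gives $G(s,a)\ge c\alpha$ on $Q$. By Markov's inequality, the set
$$W=\{a\in Q:\ c\alpha/2\le G_\gamma(s,a)\le\alpha/\delta\}$$
has a complement $E_\gamma=Q\setminus W$ of size $\lesssim\delta|Q|$. Apply Lemma 3.1 in $\Gamma\setminus\gamma$ with $\mu=c'\delta\mathbf 1_W/(n^3g)$ and $c'$ small. For $a\in W$ we have $G_\gamma(a,s)-(G_\gamma\mu G_\gamma)(a,s)\ge c\alpha/4$, whence
$$G_\gamma(\gamma_*,s)\gtrsim\delta\alpha\,G_\gamma[W]/g .$$
So the continuations of $\gamma$ to $s$ contribute $\gtrsim\delta^2\alpha\rho(\gamma)G_\gamma[Q\setminus E_\gamma]$ to $\mathcal L(y,s;Q,Q)$.

By (2.6) and (3.2), we conclude that
$$2\Upsilon(s,Q,Q,Q)\ge\mathcal L(Q,Q;s,Q)+\mathcal L(Q,s;Q,Q)\gtrsim\alpha g .\qquad∎$$

### 3.3. Hitting estimates for backbones

The next proposition is the central step of the paper.

**Proposition 3.5.** *Let $\Gamma$ be regular in $\Lambda_{Mn}(z)$, with all couplings at most $n^{-10}$. Put $Q=\Lambda_n(z)$ and $B=\Lambda_{3n}(z)$. Let $s\notin\Lambda_{5n}(z)$, and let $t$ be any vertex.*

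*(a) The walks $s\to t$ that visit $Q$ have total weight $\lesssim G(s,Q)G(Q,t)/g(n)$.*

*(b) For each $\varepsilon>0$ there exist $\delta>0$ and $n_0$, depending on $\varepsilon$ only, such that for $n\ge n_0$,*
$$\mathbb P^{s,t}\big[\text{the backbone visits }Q\text{, and }\ell_\gamma(B,B)<\delta g(n)\text{ at its first visit}\big]\le\varepsilon .$$

*Proof.* Let $H(n)$ be the best constant in (a) at scale $n$, over all networks, edge orders and vertices $s,t$. Decomposing at the first visit to $Q$ and using (2.5) gives $H(n)\le|Q|^2$.

Let $K$ be large and let $R$ be large depending on $K$. We compare the scales $n=R$ and $r=\lfloor R/K\rfloor$, taking $z=0$ and $B=\Lambda_{3R}$. Implicit constants do not depend on $K$.

A *cell* is a box $P=\Lambda_r(x)$ with $x\in r\mathbb Z^3$ and $R\le|x|\le2R$. Its *layer* is $j(P)=|x|/r$. There are $\asymp K$ layers, each with $\lesssim K^2$ cells. By (2.4), for $y\in B$,
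$$\frac1{|P|}\sum_{y'\in P}g(|y-y'|)\lesssim\frac{g(r)}{1+\big|\,j(P)-|y|/r\,\big|}. \tag{3.3}$$

*Step 1: weights on cells.* A walk from $s$ *approaches* $P=\Lambda_r(x)$ at the first time $\tau_P$ at which it lies in $\Lambda_{Mr}(x)$. At that time the remaining network is still regular in $\Lambda_{Mr}(x)$. Let $N_j(\tau)$ be the number of cells of layer $j$ approached by time $\tau$, and set
$$w(P)=\Big(\max_j2^{-|j-j(P)|}N_j(\tau_P)\Big)^{-1}.$$
Set $w(P)=0$ if $P$ is not approached. The $i$-th cell approached in a layer has weight at most $1/i$. Hence
$$\text{each layer has total weight }\lesssim\log K. \tag{3.4}$$

Consider a walk stopped at its first visit to $\Lambda_R$. We claim that the cells that it *visits* have total weight $\gtrsim K/\log K$.

The final counts satisfy $1\le N_j\lesssim K^2$. Given $j$, let $j^*$ maximize $2^{-|j-j^*|}N_{j^*}$. Then $|j-j^*|\lesssim\log K$, and $2^{-|j^*-j'|}N_{j'}\le N_{j^*}$ for all $j'$. Thus every approached cell of layer $j^*$ has weight at least $1/N_{j^*}$, and this layer has total weight at least $1$. It follows that the approached cells in the middle half of the layers have total weight $\gtrsim K/\log K$.

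If $P$ is one of these cells, then at time $\tau_P$ the walk lies in a cell $P'$ with $|j(P')-j(P)|\le M+1$ and $\tau_{P'}\le\tau_P$. Hence $w(P)\le2^{M+1}w(P')$. Each $P'$ arises from boundedly many $P$, and the claim follows.

*Step 2: discarding cells that are well correlated with $t$.* We may assume that $G(B,t)>0$. Put
$$b=C_1\frac{(\log K)^3}{K}\,\frac{g(r)}{g(R)}\,G(B,t),$$
and call a cell *good* if $G(P,t)\le b$. Suppose that $k$ layers contain a cell that is not good, and choose one such cell in each. By (3.3), Lemma 3.2(c) applies with $G'=G$, source $t$, and
$$\mu=\frac{c}{g(r)\log K}\sum_{P\text{ chosen}}\frac{\mathbf 1_P}{|P|}.$$
It gives $kb/(g(r)\log K)\lesssim G(B,t)/g(R)$, that is, $k\lesssim K/(C_1\log^2K)$. Fix $C_1$ large. By (3.4) and Step 1, every walk stopped at its first visit to $\Lambda_R$ satisfies
$$\sum_{P\text{ good and visited}}w(P)\gtrsim K/\log K. \tag{3.5}$$

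*Step 3: walks that cause little loss.* Let $\delta=c_1K^{-6}$, with $c_1$ a small absolute constant. Let $\mathcal T$ consist of the walks from $s$ stopped when $\ell_\gamma(B,B)$ first reaches $\delta g(R)$. By (2.7), a walk with no proper initial segment in $\mathcal T$ has $\ell_\gamma(B,B)\le2\delta g(R)$. For such a walk and any cell $P$, our choice of $\delta$ gives
$$\ell_\gamma(P,P)\le\delta_0g(r),\qquad|E_{\gamma,P}|\le\delta_0|P|, \tag{3.6}$$
where $E_{\gamma,P}=\{y\in P:\ell_\gamma(y,B)>G(y,B)/2\}$.

Let $\mathcal W$ be the total weight of the walks $s\to t$ that visit $\Lambda_R$ and have $\ell_\gamma(B,B)<\delta g(R)$ at their first visit. Let $\mathcal S_P$ be the set of walks from $s$ that are stopped at $\tau_P$ and have no proper initial segment in $\mathcal T$. The weight $w(P)$ is determined at time $\tau_P$. We use (3.5), and then the definition of $H(r)$ in $\Gamma\setminus\gamma$ for each good cell:
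$$\frac K{\log K}\,\mathcal W\lesssim H(r)\frac b{g(r)}\sum_P\sum_{\gamma\in\mathcal S_P}\rho(\gamma)\,w_\gamma(P)\,G_\gamma(\gamma_*,P). \tag{3.7}$$

Fix $\gamma\in\mathcal S_P$. On $P\times P$, the loss caused by a continuation in $\Gamma\setminus\gamma$ is at most the loss caused by the whole walk in $\Gamma$. So by (3.6), the continuations of $\gamma$ that end in $\mathcal T$ form a $\delta_0$-admissible stopping set for $P$. By (3.1), the double sum in (3.7) is
$$\lesssim\sum_{\gamma\in\mathcal T}\rho(\gamma)\sum_P\frac{w_\gamma(P)}{|P|}\sum_{y\in P\setminus E_{\gamma,P}}G_\gamma(\gamma_*,y).$$
For fixed $\gamma\in\mathcal T$, (3.3) and (3.4) show that Lemma 3.2(c) applies with $G'=G_\gamma$ and
$$\mu=\frac c{g(r)\log^2K}\sum_P\frac{w_\gamma(P)}{|P|}\mathbf 1_{P\setminus E_{\gamma,P}} .$$
Using (2.5) as well, we find that the double sum is
$$\lesssim\log^2K\,\frac{g(r)}{g(R)}\sum_{\gamma\in\mathcal T}\rho(\gamma)G_\gamma(\gamma_*,B)\le\log^2K\,\frac{g(r)}{g(R)}\,G(s,B).$$
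Insert this and the value of $b$ into (3.7). Since $g(r)/g(R)\lesssim K^{3/2}$,
$$\mathcal W\lesssim H(r)\,\frac{(\log K)^6}{\sqrt K}\,\frac{G(s,B)G(B,t)}{g(R)}. \tag{3.8}$$

*Step 4: conclusion.* The other walks $s\to t$ visiting $\Lambda_R$ have loss at least $\delta g(R)$. By (2.6) and (2.3), their total weight is at most $2G(s,B)G(B,t)/(\delta g(R))$. Lemma 3.2(a) lets us replace $B$ by $\Lambda_R$ in the averages. For a suitable fixed $K$ and all large $R$, we obtain
$$H(R)\le\tfrac12H(\lfloor R/K\rfloor)+C(K).$$
Hence $H$ is bounded, which is (a). Now (3.8) and Lemma 3.2(b) give $\mathcal W\lesssim(\log K)^6K^{-1/2}G(s,t)$ for every large $K$, which is (b). ∎

**Corollary 3.6 (Harnack inequality and gluing).** *Let $\Gamma$ be regular in $\Lambda_{Mn}(z)$ and let $s,t\notin\Lambda_{5n}(z)$. Then $G(s,x)\asymp G(s,y)$ for $x,y\in\Lambda_n(z)$, and*
$$G(s,t)\gtrsim G(s,z)G(z,t)/g(n). \tag{3.9}$$

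*Proof.* Split the edges and apply Proposition 3.5(a) with target $x\in Q$. This gives $G(s,x)\lesssim G(s,Q)$. Conclude by Lemma 3.2(a) and (b). ∎

By a *Harnack chain* we mean a bounded number of applications of the first statement to overlapping boxes.

## 4. Proof of Theorem 1.1

Let $a(r,R)$ be the probability of $\Lambda_r\leftrightarrow\partial\Lambda_R$ in $\Lambda_R$ with wired boundary conditions. Let $e^{-I(n)}$ be the probability that $\mathcal A(n,2n)$ is not crossed when $\partial\Lambda_n\cup\partial\Lambda_{2n}$ is wired together. Closing all edges that leave $\Lambda_n$ shows that $I(n)\lesssim n^2$.

In Section 4.1 we pass from backbones to FK clusters. In Section 4.2 we show that $I$ is bounded, which gives part (ii). Sections 4.3 and 4.4 deal with part (i).

### 4.1. From backbones to FK clusters

**Lemma 4.1.** *For each $\varepsilon\in(0,1)$ there exist $C_\varepsilon$ and $r_\varepsilon$ such that, for $r\ge r_\varepsilon$, $k\ge1$ and $R\ge4^{k+2}r$,*
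$$a(r,R)\le C_\varepsilon\frac{\pi(R)}{\pi(4^kr)}+2\varepsilon^kI(r)\,a(2r,R).$$

*Proof.* Identify $\partial\Lambda_R$ to one vertex $t$, and write $\phi$ for the resulting measure. Condition on the edges of $\Lambda_{2r}$. Let $\Gamma$ be the remaining network, with its edges split into couplings at most $R^{-10}$. Let $s_1,\dots,s_N$ be the vertices of $\Gamma$ that come from clusters joining $\Lambda_r$ to $\partial\Lambda_{2r}$.

Put $R_i=4^{i+1}r$ and $n_i=\lfloor R_i/2M\rfloor$. For $1\le i\le k$, cover $\partial\Lambda_{R_i}$ by a bounded number of boxes $\Lambda_{n_i}(z)$ with $|z|=R_i$. Call the corresponding boxes $B=\Lambda_{3n_i}(z)$ the *test boxes of stage $i$*.

Follow the backbone from $s_j$ to $t$. When it first reaches $\partial\Lambda_{R_{i-1}}$, the remaining network is regular in all the boxes $\Lambda_{Mn_i}(z)$ of stage $i$. When it first reaches $\partial\Lambda_{R_i}$, it lies in one of the boxes $\Lambda_{n_i}(z)$. By Proposition 3.5(b), there is $\delta=\delta(\varepsilon)$ such that at that time, with conditional probability at least $1-\varepsilon$, some test box of stage $i$ has $\ell_\gamma(B,B)\ge\delta g(n_i)$. So the probability that this fails at all $k$ stages is at most $\varepsilon^k$.

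Let $\mathcal C$ be the cluster of $t$, and put
$$\ell_{\mathcal C}(x,y)=G_\Gamma(x,y)-G_{\Gamma\setminus\mathcal C}(x,y)\mathbf 1_{x,y\notin\mathcal C}\ \ge0 .$$
Let $\mathcal O$ be the event that $\ell_{\mathcal C}(B,B)\ge\delta g(n_i)$ for some $i$ and some test box $B$ of stage $i$. In the coupling of Section 2.4 the backbone lies in $\mathcal C$, so $\ell_\gamma\le\ell_{\mathcal C}$. Therefore
$$\phi_\Gamma[s_j\leftrightarrow t,\ \mathcal O^c]\le\varepsilon^k\phi_\Gamma[s_j\leftrightarrow t].$$
Sum over $j$ and average over the edges of $\Lambda_{2r}$:
$$a(r,R)\le\phi[\mathcal O]+\varepsilon^k\phi\big[N\,\mathbf 1_{\Lambda_{2r}\leftrightarrow t}\big].$$
The last event depends only on the edges outside $\Lambda_{2r}$. Given these edges, $N$ has mean at most $I(r)/\log2\le2I(r)$, by Lemma 2.3 and Jensen's inequality.

It remains to bound $\phi[\mathcal O]$. By the domain Markov property, $\ell_{\mathcal C}(x,y)$ has mean $\phi[x\leftrightarrow y\leftrightarrow t]$. For $x,y$ in a test box, this is $\lesssim\pi(|x-y|)\pi(R)$ by Theorem 2.1(b), (c) and Lemma 2.2. Hence $\ell_{\mathcal C}(B,B)$ has mean $\lesssim\pi(n_i)\pi(R)$. Markov's inequality and (2.4) give
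$$\phi[\mathcal O]\lesssim\delta^{-1}\sum_{i\le k}\frac{\pi(R)}{\pi(n_i)}\lesssim\delta^{-1}\frac{\pi(R)}{\pi(4^kr)} .\qquad∎$$

### 4.2. The upper bound

*Proof of Theorem 1.1(ii).* Fix $n$ and let $I^*=\max\{1,I(1),\dots,I(n)\}$. Take $\varepsilon=2^{-8}$, and let $k\ge1$ be the smallest integer with $2\varepsilon^kI^*\le1/4$. Then $16^k\lesssim\sqrt{I^*}$.

For $m\le n$, put $R=\lfloor m/3\rfloor$ and $r=\lfloor R/(C_24^k)\rfloor$, where $C_2$ is a large absolute constant. If $r<r_\varepsilon$, then $I(m)\lesssim m^2\lesssim16^k$.

Otherwise, Lemma 4.1 and (2.4) give $a(r,R)\le1/2$. Cover $\partial\Lambda_{3m/2}$ by $\lesssim(m/r)^2$ boxes $\Lambda_r(z)$ centred on it. If none of them is connected to the corresponding $\partial\Lambda_R(z)$, then $\mathcal A(m,2m)$ is not crossed. The FKG inequality gives $I(m)\lesssim(m/r)^2\lesssim16^k$.

Thus $I^*\lesssim\sqrt{I^*}$, and so $\sup_nI(n)<\infty$.

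Now let $\Omega$, $A$, $\xi$ and $n$ be as in the theorem. For bounded $n$, close all edges incident to $A$. Otherwise, cover $\{x:\operatorname{dist}(x,A)=\lfloor n/2\rfloor\}$ by $\lesssim L^3$ boxes $\Lambda_m(z)$ centred on this set, with $m=\lfloor n/8\rfloor$. No vertex of $\Lambda_{2m}(z)$ is wired. So each annulus $z+\mathcal A(m,2m)$ is uncrossed with probability at least $e^{-I(m)}$. The FKG inequality concludes the proof. ∎

**Proposition 4.2.** *For $1\le r\le R/2$ and all $\xi$, $\ \phi^\xi_{\mathcal A(r,R)}[\partial\Lambda_r\leftrightarrow\partial\Lambda_R]\lesssim\pi(R)/\pi(r)$.*

*Proof.* Let $f(r)=a(r,R)\pi(r)/\pi(R)$. Since $I$ is bounded, Lemma 4.1 with $\varepsilon=1/2$ and a large fixed $k$ gives $f(r)\le C+f(2r)/2$ for $r_\varepsilon\le r\le4^{-k-2}R$. For larger $r\le R$, $f(r)\lesssim1$ by (2.4). For $r<r_\varepsilon$, use the monotonicity of $a$. Hence $a(r,R)\lesssim\pi(R)/\pi(r)$.

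In the annulus we may assume that $R\ge4r$. Up to a factor $2$, we may also assume that each boundary component is wired separately. A crossing implies the increasing event that $\mathcal A(2r,R)$ is crossed. By Lemma 2.4 with $S=\partial\Lambda_r$ and Theorem 1.1(ii), that event has probability $\lesssim a(2r,R)$. ∎

### 4.3. Touching a free face

We next show that macroscopic clusters reach a flat free boundary. The idea of doing this by a first-moment estimate and an induction on scales is taken from the planar argument of [DMT].

Let $\kappa$ be a large absolute constant, chosen below, and put
$$F_n=[-n,n]^2\times\{0\},\quad U_n=\Lambda_{2n}\cap\{x_3\ge0\},\quad D_n=\Lambda_{\kappa n}\cap\{x_3\ge0\},\quad y_n=(0,0,10n).$$
Write $\partial U_n=U_n\cap\partial\Lambda_{2n}$ and
$$p(n)=\phi^{\rm free}_{D_n}[y_n\leftrightarrow F_n]/\pi(n).$$
Let $q(n)$ be the probability of $F_n\leftrightarrow\partial U_n$ in $D_n$ when $D_n\cap\partial\Lambda_{\kappa n}$ is wired. By Theorem 1.1(ii), $1-q(n)\gtrsim1$.

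**Lemma 4.3.** *If $\kappa$ is large enough, then for each $\varepsilon>0$ and all large $n$, $\ q(n)\le\varepsilon+C_\varepsilon\sqrt{p(n)}$.*

*Proof.* Let $\phi=\phi^{\rm free}_{D_n}$ and $q_0=\phi[F_n\leftrightarrow\partial U_n]$. By Lemma 2.4 and Theorem 1.1(ii), $q(n)\lesssim q_0$. Let $\theta$ be small and $h=\lfloor\theta n\rfloor$. A cluster joining $F_n$ to $\partial U_n$ has at least one of the following three properties.

*(1) It reaches $\partial\Lambda_{\kappa n/2}$.* Condition on the edges of $U_n$ and use Proposition 4.2. This case has probability $\lesssim\kappa^{-1/2}q_0$, which is at most $q_0/2$ for large $\kappa$.

*(2) It is contained in $\{x_3<h\}$.* Let $S=D_n\cap\{x_3\le h\}$. A connected subgraph of $\{x_3<h\}$ is at least as likely to be a cluster under $\phi^{\rm free}_S$ as under $\phi$. Indeed, the event that all other edges touching it are closed is decreasing, and given this event the two measures agree on it. So this case has probability at most the expected number of clusters joining $F_n$ to $\partial U_n$ under $\phi^{\rm free}_S$.

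Exploring these clusters one at a time bounds their expected number by $v/(1-v)$, where $v=\phi^{\rm free}_S[F_n\leftrightarrow\partial U_n]$. There are $\gtrsim1/\theta$ disjoint vertical translates of $S$ below height $n$, and $\phi$ dominates the product of their free measures. A crossing in any one of them joins $\Lambda_n$ to $\partial\Lambda_{2n}$. Theorem 1.1(ii) gives $(1-v)^{c/\theta}\gtrsim1$, so $v\lesssim\theta$.

*(3) It contains a point of $\Lambda_{\kappa n/2}$ at height $h$.* Cover these points by $C_\theta$ boxes $\Lambda_m(z)$ centred at such points, with $m=\lfloor h/100\rfloor$, and fix one of them. Condition on the edges of $T=D_n\cap\{x_3\le h/4\}$ and of $\Lambda_{2m}(z)$, and let $\Gamma$ be the remaining network.

Let $N$ count the clusters of $T$ joining $F_n$ to the top of $T$. Let $N'$ count the clusters of $\Lambda_{2m}(z)$ joining $\Lambda_m(z)$ to $\partial\Lambda_{2m}(z)$. By Lemma 2.3 and Theorem 1.1(ii), their fourth moments are at most $C_\theta$. Put $X=\phi_\Gamma[y_n\leftrightarrow F_n]/\pi(n)$. Then $X\lesssim1$ and $X$ has mean $p(n)$.

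Let $s$ and $t$ be clusters of the two kinds, viewed as vertices of $\Gamma$. Every walk $s\to t$ visits $\partial\Lambda_{10m}(z)$, which we cover by boundedly many boxes $Q$ of radius $\lfloor m/M\rfloor$. For each of them, $G_\Gamma(Q,t)\lesssim\pi(m)$. A Harnack chain gives $G_\Gamma(s,Q)\le C_\theta G_\Gamma(s,y_n)\le C_\theta\pi(n)X$. Proposition 3.5(a) then yields $G_\Gamma(s,t)\le C_\theta X$. Therefore
$$\phi[F_n\leftrightarrow\Lambda_m(z)]\le C_\theta\,\phi[NN'X]\le C_\theta\sqrt{p(n)} .$$

The three cases together give $q_0\lesssim\theta+C_\theta\sqrt{p(n)}$. ∎

**Lemma 4.4.** *Let $\kappa$ be large enough, let $1\le r\le R/100$, and put $D'=D_R\cap\{x_3>2r\}$. For every $x\in F_{R/2}$,*
$$G_{D'}(x+y_r,\,y_R)\gtrsim(r/R)\,g(R).$$

*Proof.* Consider the cylinder $[-\kappa R,\kappa R]^2\times\mathbb Z/2(\kappa R+1-2r)\mathbb Z$. The reflection $\vartheta$ in the plane $\{x_3=2r\}$ fixes two planes, and $D'$ is one of the two components of their complement. Condition on the spins in these planes. By symmetry and (2.1), for $y,a\in D'$,
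$$G_{\rm cyl}(y,a)-G_{\rm cyl}(\vartheta y,a)\le G_{D'}(y,a).$$
Let $\psi(k)=G_{\rm cyl}(x,ke_3)$. Taking $y=x+y_r$ and $a_d=(2r+d)e_3$ gives
$$G_{D'}(y,a_d)\ge\psi(d-8r)-\psi(d+8r).$$
Let $\kappa'\ge10$ be an integer and let $\kappa$ be large compared with $M\kappa'$. By Lemma 2.2, $\psi(k)\asymp g(k)$ for $R/2\le k\le2\kappa'R$, with constants independent of $\kappa'$. Summing over $R\le d\le\kappa'R$, the right side telescopes to at least $16r\,(c-C/\kappa')g(R)$.

Fix $\kappa'$ large. Then $G_{D'}(y,a_d)\gtrsim(r/R)g(R)$ for some $d$ in this range. A Harnack chain along the vertical axis moves $a_d$ to $y_R$. ∎

We now fix $\kappa$.

**Proposition 4.5.** $\inf_np(n)>0$.

*Proof.* Let $K$ be large, $R$ large depending on $K$, and $r=\lfloor R/K\rfloor$. For any $k\le cK^2$, we can choose $x_1,\dots,x_k\in F_{R/2}$ so that the sets $x_i+D_r$ are disjoint. Write $F^i$, $U^i$, $y^i$ for the translates of $F_r$, $U_r$, $y_r$ by $x_i$. We claim that
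$$(k-1)q(r)\le\tfrac12\quad\Longrightarrow\quad p(R)\gtrsim kK^{-7/4}p(r). \tag{4.1}$$

Under $\phi=\phi^{\rm free}_{D_R}$, explore the clusters of the points $s\in\bigcup_iF^i$ in a fixed order. Let $G^s$ be the two-point function of $D_R$ after removing the clusters of the earlier points, with $G^s(s,\cdot)=0$ if $s$ has been removed. Let $\mathcal G_s$ be the event that none of these earlier clusters meets $\bigcup_i\partial U^i$.

On $\mathcal G_s$, the remaining graph contains $D'$. For $s\in F^i$, (3.9) around $y^i$ and Lemma 4.4 give
$$G^s(s,y_R)\gtrsim G^s(s,y^i)\,\frac{g(R)}{Kg(r)} .$$
Therefore
$$\phi[y_R\leftrightarrow F_R]\ge\sum_s\phi\big[G^s(s,y_R)\big]\gtrsim\frac{g(R)}{Kg(r)}\sum_{i=1}^k\sum_{s\in F^i}\phi\big[\mathbf 1_{\mathcal G_s}G^s(s,y^i)\big].$$
The inner sum is at least the probability that the following three events occur:

- no $F^j$ with $j\ne i$ is connected to $\partial U^j$;
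- $y^i\leftrightarrow F^i$;
- no cluster other than that of $y^i$ joins $F^i$ to $\partial U^i$.

The first event has probability at least $1/2$. Given the edges in the sets $U^j$ with $j\ne i$, the second has probability at least $p(r)\pi(r)$. Given also the cluster of $y^i$, the third has probability at least $1-q(r)\gtrsim1$. Thus $p(R)\gtrsim kK^{-1}p(r)\pi(R)/\pi(r)$, and (4.1) follows from (2.4).

Fix $K$ so large that the conclusion of (4.1) with $k=\lfloor cK^2\rfloor$ implies $p(R)\ge2p(r)$. By Lemma 4.3, there is $p_0>0$ such that the hypothesis of (4.1) holds for this $k$ whenever $r$ is large and $p(r)\le p_0$. If $p(r)>p_0$, use $k=1$ instead. For all large $R$, this gives
$$p(R)\ge\min\{2p(\lfloor R/K\rfloor),\ c(K)p_0\}.$$
Every $p(n)$ is positive, so the proposition follows by induction. ∎

### 4.4. The lower bound

**Lemma 4.6.** *Let $\Omega\subset\mathbb Z^3$ be finite and contain disjoint isometric copies of $D_r$ and $D_{r'}$, with no edge of $\Omega$ leaving either copy through its floor $\{x_3=0\}$. Let $F,U,y$ and $F',U',y'$ be the corresponding copies of $F_r,U_r,y_r$ and of $F_{r'},U_{r'},y_{r'}$. Then*
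$$\phi^{\rm free}_\Omega[F\leftrightarrow F']\gtrsim\frac{G_{\Omega\setminus(U\cup U')}(y,y')}{\pi(r)\pi(r')} .$$

*Proof.* Write $\phi=\phi^{\rm free}_\Omega$. Condition on the edges of $U$ and $U'$, and let $\Gamma$ be the remaining network. Let $N$ count the clusters of $U$ joining $F$ to $\partial U$, and put $X=\phi_\Gamma[y\leftrightarrow F]/\pi(r)$. Define $N'$ and $X'$ likewise.

If $XX'>0$, some clusters $s,s'$ of these two kinds satisfy $G_\Gamma(s,y)\ge\pi(r)X/N$ and $G_\Gamma(s',y')\ge\pi(r')X'/N'$. Apply (3.9) around $y$ and then around $y'$. (For bounded $r$ or $r'$, Griffiths' inequality serves instead.) We get
$$\phi_\Gamma[F\leftrightarrow F']\ge G_\Gamma(s,s')\gtrsim\frac{XX'}{NN'}\cdot\frac{G_{\Omega\setminus(U\cup U')}(y,y')}{\pi(r)\pi(r')} .$$
The variables $X$ and $X'$ are bounded and increasing. Proposition 4.5 and the FKG inequality give $\phi[XX']\gtrsim1$. Lemma 2.3 and Theorem 1.1(ii) give $\phi[NN']\lesssim1$. By the Cauchy–Schwarz inequality,
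$$\phi\Big[\frac{XX'}{NN'}\Big]\ge\frac{\phi[XX']^2}{\phi[XX'NN']}\gtrsim1 .\qquad∎$$

*Proof of Theorem 1.1(i).* We may assume that $\xi$ is free and, by finite energy, that $n$ is large. Apply Lemma 4.6 with $r=r'=\lfloor n/4\kappa\rfloor$, placing the two floors at the centres of the two faces. Lemma 2.2 near $y$, followed by a Harnack chain of length depending only on $L$, gives $G_{\Omega\setminus(U\cup U')}(y,y')\ge c(L)g(n)$. ∎

## 5. Applications

### 5.1. Quasi-multiplicativity

*Proof of Theorem 1.2.* The upper bound is Proposition 4.2. For the lower bound, we may take $\xi$ free. By finite energy and the FKG inequality, we may assume that $r$ is large.

Apply Lemma 4.6 in $\Omega=\mathcal A(r,R)$. Place a copy of $D_{r/4\kappa}$ at the centre of an inner face and a copy of $D_{R/8\kappa}$ at the centre of an outer face. It suffices to show that $G_{\Omega\setminus(U\cup U')}(y,y')\gtrsim g(R)$. If $R/r$ is bounded, this follows from Lemma 2.2 and a Harnack chain.

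Otherwise, let $\lambda$ be a large constant, much smaller than $R/r$, and choose $x,x'$ with $|x|=\lambda r$ and $|x'|=\lfloor R/2M\rfloor$. In $\Lambda_{R/2}$, the correlation of $x$ and $x'$ is $\asymp g(R)$ by Lemma 2.2. Pin $S=\Lambda_{2r}$ to $+1$. Theorem 2.1(b) and Proposition 4.2 give
$$\langle\sigma_x\rangle^{S+}\lesssim\pi(\lambda r),\qquad\langle\sigma_{x'}\rangle^{S+}\lesssim\pi(R)\cdot\frac{\pi(R)}{\pi(r)} .$$
The product is $\lesssim\lambda^{-1/2}g(R)$. For large $\lambda$, (2.2) therefore yields $G_{\Lambda_{R/2}\setminus S}(x,x')\gtrsim g(R)$. Two Harnack chains in $\Omega\setminus(U\cup U')$ move $x$ to $y$ and $x'$ to $y'$. ∎

### 5.2. Mixing

*Proof of Theorem 1.3.* Let $\alpha$ be the largest crossing probability of $\mathcal A(r,R)$ over all boundary conditions. By Theorem 1.1(ii), Proposition 4.2 and (2.4), $1-\alpha\gtrsim1$ and $\alpha\lesssim(r/R)^{1/2}$.

The density of $\phi^\xi_{\Lambda_R}$ with respect to $\phi^{\rm free}_{\Lambda_R}$ is an increasing function. Its conditional expectation given the edges of $\Lambda_r$ is therefore increasing too. So the ratio of the two marginals on $\Lambda_r$ is largest at the all-open configuration and smallest at the all-closed one. Lemma 2.4 applies to these two events with $\theta=1-\alpha$. Hence, for every $E$ depending on the edges of $\Lambda_r$,
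$$(1-\alpha)\,\phi^{\rm free}_{\Lambda_R}[E]\le\phi^\xi_{\Lambda_R}[E]\le(1-\alpha)^{-1}\phi^{\rm free}_{\Lambda_R}[E].$$
Apply this to both $\xi$ and $\xi'$. ∎

### 5.3. Crossing clusters and interfaces

*Proof of Corollary 1.4.* Combine Lemma 2.3 with Theorem 1.1(ii). ∎

*Proof of Corollary 1.5.* Let $\xi$ wire the two faces $F,F'$ together and leave all other vertices free. The FK expansion gives $Z_n^{+-}/Z_n^{++}=\phi^\xi_{\Lambda_n}[F\not\leftrightarrow F']$. By the two parts of Theorem 1.1, this lies in $[\eta,1-\eta]$. ∎
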